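\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\TT}{\mathcal T}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sI}{\mathsf I}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
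\DeclareMathOperator{\im}{Im}

\begin{document}

\title[No singular continuous part for growing random trees]{The limiting spectra of recursive and preferential attachment trees have no singular continuous part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bhamidi, Evans and Sen showed that the spectral distributions of several ensembles of random trees converge to deterministic limits with dense sets of atoms, and asked whether these limits have a continuous component. We determine all three components of the Lebesgue decomposition for the random recursive tree and for the linear preferential attachment tree with any parameter $a>-1$. Our main result is that there is no singular continuous component. The limit consists of an atom at each totally real algebraic integer and a density that is positive almost everywhere.

We also show that this density is entirely due to averaging: the adjacency operator of the limiting infinite tree almost surely has pure point spectrum.
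\end{abstract}

\maketitle

\section{Introduction}

The eigenvalue distribution of a large sparse random graph usually converges, but the limit is seldom explicit, and even its type is hard to find. For random trees, convergence was established by Bhamidi, Evans and Sen \cite{BES12}. Their main theorem says that if an ensemble converges in the probability fringe sense, then the spectral distributions of the adjacency matrices have a deterministic limit $F$, the masses of individual points converge, and repeated subtrees produce atoms of $F$. In \cite[Remark~4.3]{BES12} they ask whether $F$ contains anything besides atoms.

The atoms are now well understood. Salez identified their possible locations and gave a formula for their masses \cite{Sal15,Sal20}. Dadedzi and Wagner \cite{DW24} proved a central limit theorem for the multiplicity of an eigenvalue of the random recursive tree.

Work on the rest of the measure has concentrated on trees with several ends. Bordenave, Sen and Vir\'ag \cite{BSV17} found a continuous component for unimodular trees with at least two ends. Arras and Bordenave \cite{AB23} found an absolutely continuous component for Galton--Watson trees with large and concentrated degrees. Recently, Bordiga, Cipolloni and Salvi \cite{BCS26} showed that the averaged spectral measure of every supercritical Galton--Watson tree with finite mean has such a component, with an almost everywhere positive density on the natural interval. These results do not exclude a singular continuous component in general. They also do not apply to the limits in \cite{BES12}, which have one end.

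Here we rule out a singular continuous component for random recursive trees and all linear preferential attachment trees. There are two obstacles. First, the limiting tree is a half-line decorated with finite trees, so it has no continuously distributed matrix entry over which to average as in \cite{Weg81}. Second, estimates that hold at Lebesgue almost every energy cannot detect a singular measure.

We deal with the first obstacle by showing that the decorations far along the half-line are continuously distributed for all practical purposes. Their Green functions have small Fourier transforms up to doubly exponentially large frequencies. The mechanism is an elementary estimate of sum-product type: adding independent variables and then taking a reciprocal extends Fourier decay from frequency $U$ to frequency $U^{4/3}$.

We deal with the second obstacle by comparing the continuous part of $F$ with an atomic measure that counts the eigenvalues of finite trees. At a typical point of the former, the latter is locally smaller. Hence any regularity of $F$ limits the resonances with finite trees, and this in turn improves the regularity of $F$.

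Several ideas are borrowed. Harmonic analysis of random M\"obius maps was used to obtain densities of states for discrete disorder by Bourgain \cite{Bou14} and in \cite{BCS26}, in both cases for stationary recursions, which ours is not. The conversion of a complex energy into Cauchy noise goes back to Lloyd \cite{Llo69}. The exclusion of double resonances, and the way we pass from finite-volume Green functions to eigenfunctions, come from multiscale analysis \cite{DK89}. Pure point spectrum on a one-ended tree was proved by Aizenman and Warzel \cite{AW06}, for the canopy tree with a continuously distributed potential.

\section{Two random tree models and their limits}

Both models begin with a single root and add one leaf at a time.

\medskip\noindent
{\bf Random recursive tree:} The parent of the new vertex is uniform among the existing vertices. For this model we put $\beta:=0$.

\medskip\noindent
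{\bf Linear preferential attachment tree:} A vertex with $j$ children becomes the parent with probability proportional to $j+1+a$, where $a>-1$. For this model we put $\beta:=1/(1+a)$.

\medskip
Each model embeds in the branching process in which an individual with $j$ children gives birth at rate $1+\beta j$. Let $\sP_t$ be the law of the family tree at time $t$. The mean size of this tree is at most $e^{(1+\beta)t}$.

The birth process is a mixed Poisson process. Each individual has a \emph{weight} $W$, which is gamma distributed with shape $1/\beta$ and mean $1$ (with $W=1$ if $\beta=0$). Given $W$, the individual gives birth at age $s$ at rate $We^{\beta s}$. Consequently, under $\sP_t$ and given the weight of the root, the subtrees at the children of the root form a Poisson collection of finite rooted trees, a \emph{Poisson forest}, with intensity $W\sI_t$, where
\[
\sI_t:=\int_0^t e^{\beta(t-s)}\,\sP_s\,ds .
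\]
The total mass of $\sI_t$ is at most $te^{\beta t}$. For $t\ge1$, the mass it gives to the one-vertex tree is of order $e^{\beta t}$.

The fringe limits of the two models are known \cite{NJ84,Ald91,RTV07}. The next description is \cite[Construction~3.7]{BES12} after a change of time scale. It uses the fact that conditioning a mixed Poisson process to have a point at a given place size-biases its weight.

\begin{Construction}
Let $t_0,\,t_1-t_0,\,t_2-t_1,\dots$ be exponential variables, the first with rate $1+\beta$ and the others with rate $1$. Let $W_0$ have the law of $W$ and let $W_1,W_2,\dots$ have the size-biased law. All of these are independent, and we call $(t_k,W_k)_{k\ge0}$ the \emph{environment}. Given the environment, let $\FF_0,\FF_1,\dots$ be independent Poisson forests with intensities $W_k\sI_{t_k}$. The tree $\TT$ is obtained from a path $v_0,v_1,\dots$ by joining $v_k$ to the root of each tree of $\FF_k$. We write $\DD_k$ for the finite subtree formed by $v_0,\dots,v_k$ and their forests, rooted at $v_k$.
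\end{Construction}

The adjacency operator of $\TT$ is a bounded perturbation of a direct sum of finite symmetric matrices. It is therefore essentially self-adjoint on the finitely supported vectors. Write $A$ for its closure and $\mu_k$ for the spectral measure of $A$ at $v_k$. Fringe convergence implies local weak convergence, and expected spectral measures are continuous under the latter (\cite{BL10}, \cite[Proposition~1.4]{BSV17}). The limit in \cite[Theorem~4.1]{BES12} is thus $F=\E[\mu_0]$.

\section{Statement of results}

\subsection{The Lebesgue decomposition of the limiting spectral distribution}

Let $\mathbb A$ be the set of totally real algebraic integers.

\begin{Theorem}\label{T:main}
Let $F$ be the limiting spectral distribution of the random recursive tree, or of the linear preferential attachment tree with any parameter $a>-1$.
\begin{itemize}
\item[(a)] The measure $F$ has no singular continuous part.
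\item[(b)] More precisely,
\[
F(dx)=\sum_{\gamma\in\mathbb A}c_\gamma\,\delta_\gamma(dx)+\varrho(x)\,dx,
\]
where every $c_\gamma$ is positive and $\varrho>0$ Lebesgue almost everywhere.
\end{itemize}
\end{Theorem}

\begin{remark}\label{R:atoms}
Thus a Borel set is $F$-null exactly when it is Lebesgue null and disjoint from $\mathbb A$. The description of the atoms is known. Every eigenvalue of a finite tree is an atom \cite[Remark~4.2]{BES12}, these eigenvalues make up $\mathbb A$ \cite{Sal15}, and the expected spectral measure of a unimodular tree has no atoms outside $\mathbb A$ \cite{Sal20}.
\end{remark}

\begin{remark}
We do not treat the other two ensembles of \cite{BES12}, the uniform tree and the random binary tree. Our proof uses the fact that the degree of $v_k$ tends to infinity, which fails for both.
\end{remark}

\subsection{Localization on the limiting tree}

\begin{Theorem}\label{T:loc}
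For the same models, almost surely $A$ has pure point spectrum. Moreover, each transcendental eigenvalue is simple, and its eigenvector $\psi$ satisfies $\sum_{v\notin\DD_k}|\psi(v)|^2=O(e^{-Hk})$ for every $H>0$.
\end{Theorem}

\section{Resolvents and resonances}

From now on we fix an environment with $t_k/k\to1$ and $\log W_k=o(k)$, as holds almost surely, and $\prob$ and $\E$ are conditional on it. For large $k$,
\begin{equation}\label{dom}
W_k\sI_{t_k}\ \ge\ \sI_{k/2}\ \ge\ \int_0^{k/2}\sP_s\,ds .
\end{equation}
Let $F^*$ be the restriction of $\E[\mu_0]$ to the transcendental numbers. By Remark~\ref{R:atoms} and averaging over the environment, Theorem~\ref{T:main} follows once $F^*$ is shown to be equivalent to Lebesgue measure.

A statement holds for \emph{typical} $E$ if it holds outside a set that is null for both $F^*$ and Lebesgue measure. The letter $E$ always denotes a transcendental real number, so it is never an eigenvalue of a finite tree. Positive constants $c,C$ may depend on $\beta$, the environment and $E$. We put $I(x,\delta):=(x-\delta,x+\delta)$ and $\hat\xi(u):=\int e^{iux}\xi(dx)$.

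\subsection{Resolvent identities}

For a finite rooted tree $\bt$, let $g_\bt(z)$ be the diagonal entry of $(A_\bt-z)^{-1}$ at the root. Then $|g_\bt(z)|\le1/\dist(z,\Spec\bt)$. If $\bt_i$ are the subtrees at the children of the root, the Schur complement formula gives $g_\bt=-1/(z+\sum_ig_{\bt_i})$.

Put $S_k:=\sum_{\bt\in\FF_k}g_\bt$, $R_k:=g_{\DD_k}$ and $R_{-1}:=0$. For $\im z>0$, let $V_k$ and $G_k$ be the diagonal resolvent entries at $v_k$ of $\TT\setminus\DD_{k-1}$ and of $\TT$. Then
\begin{equation}\label{rec}
\begin{gathered}
R_k=\frac{-1}{z+S_k+R_{k-1}},\qquad V_k=\frac{-1}{z+S_k+V_{k+1}},\\
G_k=\frac{-1}{z+S_k+R_{k-1}+V_{k+1}} .
\end{gathered}
\end{equation}
We use repeatedly that $\mu_k(I(E,\eta))\le2\eta\im G_k(E+i\eta)$.

Up to sign, $\Gamma_k:=R_0R_1\cdots R_{k-1}$ is the $(v_0,v_{k-1})$ entry of the resolvent of $\DD_{k-1}$. We have
\begin{equation}\label{RN}
\mu_0(dx)=\Gamma_k(x)^2\,\mu_k(dx)\qquad\text{on }\R\setminus\Spec\DD_{k-1}.
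\end{equation}
To see this, note that for $v\in\DD_{k-1}$ the coordinate vectors satisfy
\[
Ae_v-\sum_{w}(A_{\DD_{k-1}})_{vw}e_w=\mathbf 1\{v=v_{k-1}\}\,e_{v_k}.
\]
Cramer's rule gives $P(A)e_v=P_v(A)e_{v_k}$, where $P$ is the characteristic polynomial of $\DD_{k-1}$ and the polynomial $P_v$ is the $(v,v_{k-1})$ entry of $P(x)(x-A_{\DD_{k-1}})^{-1}$. Taking spectral measures with $v=v_0$ proves \eqref{RN}. It also follows that, on the transcendental numbers, the spectral measure at every vertex is absolutely continuous with respect to $\mu_0$.

For $\im\zeta\ge0$, let $\sC_\zeta$ be the law of $\operatorname{Re}\zeta+X\im\zeta$, with $X$ standard Cauchy. Then $\hat\sC_\zeta(u)=e^{iu\zeta}$ for $u\ge0$, so $\sC_\zeta*\sC_{\zeta'}=\sC_{\zeta+\zeta'}$. The image of $\sC_\zeta$ under $\iota(y):=-1/y$ is $\sC_{-1/\zeta}$, and $\sC_\zeta\{|x|>L\}\le C|\zeta|/L$. If $\im\zeta>0$, the density of $\sC_\zeta$ at $0$ is $\pi^{-1}\im(-1/\zeta)$.

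\subsection{Concentration functions}

For a finite measure $\xi$, put $Q(\xi,r):=\sup_y\xi([y,y+r])$. We use the same notation for random variables. We need three classical inequalities, all with absolute constants; see \cite[Chapter~III]{Pet75} for the first two and \cite{Kes69} for the third.
\begin{itemize}
\item (Esseen) $Q(\xi,1/U)\le CU^{-1}\int_{-U}^U|\hat\xi(u)|\,du$.
\item (Le Cam) If $\xi$ is compound Poisson with L\'evy measure $\lambda$, then $Q(\xi,1)\le C(\int(x^2\wedge1)\,\lambda(dx))^{-1/2}$.
\item (Kesten) If $\xi$ is a probability measure with $Q(\xi,r)\le1/2$, then $Q(\xi^{*n},r)\le Cn^{-1/2}Q(\xi,r)$.
\end{itemize}

Given $E$, let $\lambda_t$ be the image of $\sI_t$ under $\bt\mapsto g_\bt(E)$, and let $Y_t$ be compound Poisson with L\'evy measure $\lambda_t$. When $\beta=0$,
\begin{equation}\label{levy}
\lambda_t=\int_0^t\prob\{-1/(E+Y_s)\in\cdot\,\}\,ds .
\end{equation}

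\begin{Lemma}\label{L:spread}
We have $Q(Y_t,1)\to0$ as $t\to\infty$. Moreover, let $\varepsilon_k:=e^{-\beta k/5}$ if $\beta>0$, and let $\varepsilon_k$ be any fixed positive constant if $\beta=0$. There is $\eta_0>0$ such that, for large $k$ and $0\le\eta\le\eta_0$,
\[
\sup_{\zeta\in\mathbb C}\prob\{|S_k(E+i\eta)-\zeta|\le2\}\le\varepsilon_k .
\]
\end{Lemma}

\begin{proof}
Let $\beta>0$. A Poisson forest with intensity $\sI_t$ has a Poisson number of one-vertex trees, with mean of order $e^{\beta t}$, and each contributes $-1/z$. Both claims follow from this and \eqref{dom}.

Let $\beta=0$, and suppose that $\int(x^2\wedge1)\,\lambda_t(dx)$ stays bounded. Then the sum of the jumps of $Y_t$ of modulus greater than $1$ is tight. Since $\lambda_t$ has mass $t$, the Cauchy--Schwarz inequality shows that the moduli of the other jumps have expected sum $O(\sqrt t)$. So $|E+Y_t|\le C\sqrt t$ with probability at least $1/2$ for all $t\ge1$. By \eqref{levy} the integral is then at least $c\log t$, a contradiction. Le Cam's inequality gives the first claim. For the second, use \eqref{dom} to split off from $\FF_k$ an independent forest with intensity $\sI_t$, for a fixed large $t$. Its contribution to $S_k(E+i\eta)$ tends to a copy of $Y_t$ as $\eta\to0$.
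\end{proof}

\subsection{Double resonances}

Define an atomic measure, carried by algebraic numbers and of mass at most $1$, by
\[
\Lambda:=\int_0^\infty e^{-(2+\beta)s}\int\sum_{\gamma\in\Spec\bt}\delta_\gamma\ \sP_s(d\bt)\,ds ,
\]
where eigenvalues are counted with multiplicity. For every Borel set $J$,
\begin{equation}\label{count}
\int\#(\Spec\bt\cap J)\,\sI_t(d\bt)\le e^{(2+\beta)t}\Lambda(J).
\end{equation}
With $b:=4+\beta$, it follows that
\begin{equation}\label{countk}
\E\,\#(\Spec\FF_k\cap J)\le Ce^{(b-1)k}\Lambda(J),\qquad \E\,\#\DD_k\le Ce^{(b-1)k}.
\end{equation}
In particular, almost surely $\#\DD_k\le e^{bk}$ for large $k$.

Put $h_x(\delta):=\Lambda(I(x,\delta))$. Let $d_x(K)$ be the largest $\delta\in[0,e^{-K}]$ with $h_x(\delta)\le e^{-K}$. It is nonincreasing in $K$, $1$-Lipschitz in $x$, and positive when $x$ is transcendental. For such $x$ set
\[
\ell_x(K):=-\log d_x(K)\ge K,\qquad M_k(x):=\exp\big(4k\,\ell_x(2bk)\big).
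\]
Let $\NN_n$ be the random set of transcendental $x$ such that
\[
\min\big(\Gamma_k(x)^2,\Gamma_{k+1}(x)^2\big)\le M_k(x)\quad\text{for all }k\ge n.
\]

\begin{Lemma}\label{L:res}
Almost surely, every transcendental $x$ belongs to some $\NN_n$.
\end{Lemma}

\begin{proof}
For $\gamma\in\R$, let $J_\gamma$ be the union of the intervals $I(x,d_x(2bk))$ that contain $\gamma$. Any compact subinterval of $J_\gamma$ is covered by two of them, so $\Lambda(J_\gamma)\le2e^{-2bk}$. The forest $\FF_k$ is independent of $\DD_{k-1}$. By \eqref{countk}, the probability that $\Spec\FF_k$ meets $J_\gamma$ for some $\gamma\in\Spec\DD_{k-1}$ is at most $Ce^{-2k}$.

Hence, almost surely, for large $k$ no interval $I(x,d_x(2bk))$ meets both spectra. Using also $\#\FF_k\le e^{bk}$, we get for all transcendental $x$
\[
\min\big(|R_{k-1}(x)|,|S_k(x)|\big)\le L:=\exp\big(\tfrac32\ell_x(2bk)\big).
\]
The numbers $\psi_k:=(-1)^k/\Gamma_k(x)$ satisfy
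\[
\psi_{k-1}=-R_{k-1}\psi_k=(x+S_k)\psi_k-\psi_{k+1}.
\]
Therefore $\max(|\psi_{k-1}|,|\psi_k|)\le(1+|x|+L)\max(|\psi_k|,|\psi_{k+1}|)$. Multiplying these inequalities proves the lemma.
\end{proof}

We record a consequence of the definition of $\NN_n$. Suppose that $\eta\le M_k(E)^{-10}$. The Lipschitz property gives $M_j(x)\le M_k(E)^2\le\eta^{-1/5}$ for $x\in I(E,\eta)$ and $j\le k$. So, by \eqref{RN}, for $n\le j\le k$,
\begin{equation}\label{big}
\mu_0(I(E,\eta)\cap\NN_n)>\eta^{1/2}\quad\Longrightarrow\quad\max_{l\in\{j,j+1\}}|G_l(E+i\eta)|\ge\tfrac14\eta^{-3/10}.
\end{equation}

\subsection{Typical energies are tame}

If $\nu$ is a finite measure carried by the transcendental numbers, then $\Lambda\perp\nu$. The differentiation theorem for measures \cite[Theorem~2.12]{Mat95} therefore gives
\begin{equation}\label{diff}
h_E(\eta)=o\big(\nu(I(E,\eta))\big)\quad\text{as }\eta\to0,\text{ for $\nu$-almost every }E.
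\end{equation}
Likewise, $h_E(\eta)=o(\eta)$ for Lebesgue almost every $E$.

\begin{definition}
Call $E$ \emph{tame} if, for some $C$ and all large $K$, we have $\ell_E(K)\le\exp(C\log^2K)$ in the case $\beta=0$, and $\ell_E(K)\le K(\log K)^C$ in the case $\beta>0$.
\end{definition}

\begin{Proposition}\label{P:tame}
A typical $E$ is tame.
\end{Proposition}

\begin{proof}
This is clear for Lebesgue almost every $E$. The measures $\E[\mu_0(\cdot\cap\NN_n)]$ increase to $F^*$. So, by \eqref{diff}, we may assume for some $n$ that $h_E(\eta)\le\E[\mu_0(I(E,\eta)\cap\NN_n)]$ for all small $\eta$.

Take $k$ large, $\eta:=M_k(E)^{-10}\le e^{-80bk^2}$ and $z:=E+i\eta$. If the event on the left of \eqref{big} occurs, then $|G_j|\ge1$ for at least $k/4-1$ indices $j\in[k/2,k]$. Since $1/G_j=1/R_j-V_{j+1}$, each such index has $|R_j|\ge1/2$ or $|V_{j+1}|\ge1/2$. One of these two alternatives thus holds for at least $k/9$ indices.

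Fix the set of these indices. Reveal the forests in increasing order for the first alternative, and in decreasing order for the second. By \eqref{rec}, Lemma~\ref{L:spread} and a union bound over the sets,
\[
h_E(\eta)\le\eta^{1/2}+2^{k+1}\varepsilon_{\lceil k/2\rceil}^{\,k/9}.
\]

If $\beta=0$, choose the constant $\varepsilon_k$ so small that the right side is at most $e^{-8bk}$. Then $\ell_E(8bk)\le40k\,\ell_E(2bk)$ for large $k$. Iterating along powers of $4$ gives $\log\ell_E(K)=O(\log^2K)$.

If $\beta>0$, we get $\ell_E(ck^2)\le40k\,\ell_E(2bk)$ instead. Thus the value of $\ell_E(K)/K$ at a large $K$ is at most a constant times its value at a point of order $\sqrt K$. Iterating $O(\log\log K)$ times completes the proof.
\end{proof}

\section{Fourier decay on a first band of frequencies}

Put $U(t):=\exp(t^{13/10})$ if $\beta>0$, and $U(t):=\exp(t^{1/4})$ if $\beta=0$.

\begin{Proposition}\label{P:start}
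Let $E$ be tame. The following hold as $t\to\infty$.
\begin{itemize}
\item[(a)] For every $\varepsilon>0$, $\lambda_{9t}\{|x|>U(t)^\varepsilon\}\to0$.
\item[(b)] Uniformly for $U(t)^{1/10}\le|u|\le U(t)$,
\[
\frac1{\log U(t)}\int(1-\cos ux)\,\lambda_t(dx)\to\infty .
\]
\end{itemize}
\end{Proposition}

\subsection{Proof for preferential attachment trees}

By \eqref{count}, $\lambda_t\{|x|>1/\delta\}\le e^{(2+\beta)t}h_E(\delta)$. Tameness therefore gives $\lambda_t\{|x|>\exp(t^{1.01})\}\to0$, which implies (a).

For (b), take $s\in[t^{3/4},t^{3/4}+1]$, $w\in[1,2]$, and a Poisson forest with intensity $w\sI_s$. Let $N$ be its number of one-vertex trees, and let $y:=E+\sum g_\bt(E)$, the sum being over the forest. For large $t$, with probability at least $1/2$,
\begin{equation}\label{good}
N\le2\E N,\qquad e^{\beta s/4}\le|y|\le\exp(t^{4/5}).
\end{equation}
The lower bound on $|y|$ comes from the fluctuations of $N$, which have order $e^{\beta s/2}$. The upper bound comes from the preceding paragraph.

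Let $r_*:=\lceil t^{3/5}\rceil$ and assume \eqref{good}. Adding $j\le r_*$ one-vertex trees to the forest multiplies its probability by at least $3^{-j}$, and it replaces $1/y$ by $\varphi(j):=1/(y-j/E)$. The $r$-th finite difference of $u\varphi$ at $0$ has modulus
\[
D_r=\frac{|u|\,r!\,|E|^{-r}}{\prod_{j=0}^r|y-j/E|}.
\]
We have $1<D_0\le U(t)$, and $\exp(-2t^{4/5})\le D_r/D_{r-1}\le e^{-\beta s/5}$ for $1\le r\le r_*$. Since $r_*s\ge t^{27/20}$, some $r\le r_*$ has $\exp(-2t^{4/5})\le D_r\le1$. For this $r$, one of $u\varphi(0),\dots,u\varphi(r)$ is at distance at least $2^{-r}D_r$ from $2\pi\mathbb Z$. Hence
\[
\sum_{j=0}^{r_*}3^j\,\E[1-\cos(u/y)]\ge c\,4^{-r_*}\exp(-4t^{4/5}),
\]
and so $\E[1-\cos(u/y)]\ge\exp(-5t^{4/5})$. The ages $s$ and root weights $w$ that we have considered carry mass at least $c\exp(\beta(t-t^{3/4}))$ in $\sI_t$. The integral in (b) is therefore at least $e^{\beta t/2}$ for large $t$. \qed

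\subsection{Proof of part (a) for random recursive trees}

Suppose that $t$ is large, $L\ge t$ and $\lambda_t\{|x|>L\}\le1/10$. Since $Y_s$ has a Poisson number of jumps with mean $s$,
\begin{equation}\label{L3}
\prob\{|E+Y_s|>L^3\}\le1/5\qquad\text{for }s\le t.
\end{equation}
Put $\Delta:=\sqrt t$. We claim that, for integers $1\le j\le\sqrt t$ and all $s\ge j\Delta$, the law of $E+Y_s$ is the sum of a measure with $Q(\cdot,L^{-6j})\le e^{-j}/4$ and a measure of mass at most $e^{-c\Delta}$.

For $j=1$ this follows from Lemma~\ref{L:spread}. For the inductive step, take $s\in[j\Delta,(j+1)\Delta]$, restrict the first measure to $[-L^3,L^3]$, and apply $\iota$. The result has mass at least $1/2$ and satisfies $Q(\cdot,L^{-6j-6})\le e^{-j}/4$. By \eqref{levy}, $\lambda_{(j+1)\Delta}\ge(\Delta/2)\xi$ for a probability measure $\xi$ with $Q(\xi,L^{-6j-6})\le e^{-j}/2$. So, for $s\ge(j+1)\Delta$, the variable $Y_s$ contains at least $\Delta/4$ independent summands with law $\xi$, except with probability $e^{-c\Delta}$. Kesten's inequality proves the claim.

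Thus $Q(Y_s,L^{-6\sqrt t})\le e^{-c\sqrt t}$ for all $s\ge t$, and \eqref{levy} gives
\begin{equation}\label{jump}
\lambda_{t^{20}}\{|x|>L^{7\sqrt t}\}\le\lambda_t\{|x|>L\}+1/t .
\end{equation}
Given $\varepsilon\le1/20$, fix a large $T\ge2/\varepsilon$, and then $L_0\ge T^{20}$ with $\lambda_{T^{20}}\{|x|>L_0\}\le\varepsilon$. Every $t\ge T$ has the form $s^{20^j}$ with $s\in[T,T^{20}]$. Applying \eqref{jump} $j$ times gives $\lambda_t\{|x|>L\}\le2\varepsilon$ for some $L$ with $\log L\le7^jt^{1/38}\log L_0$. Since $7^j\le\log t$, we conclude that
\begin{equation}\label{tight}
\lambda_t\{|x|>\exp(t^{1/30})\}\to0 .
\end{equation}
This implies (a). \qed

\subsection{Proof of part (b) for random recursive trees}

Now put $\Delta:=t^{2/3}$. By \eqref{tight}, \eqref{L3} and Lemma~\ref{L:spread}, for $s\in[\Delta,t]$ we have $2^6\le|E+Y_s|\le\exp(3t^{1/30})$ with probability at least $1/2$. So for each integer $1\le l\le t^{1/3}-1$ there is an integer $p_l\in[6,5t^{1/30}]$ such that
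\begin{equation}\label{pigeon}
\int_{l\Delta}^{(l+1)\Delta}\prob\{2^{p_l}\le|E+Y_s|<2^{p_l+1}\}\,ds\ge2\sqrt t .
\end{equation}

Let $\Sigma_l$ be the set of integers $j\ge6$ for which there is a symmetric measure $\Pi$ on
\[
\{(x,x'):2^{-j}\le|x-x'|\le2^{5-j}\}
\]
that has mass at least $\sqrt t$ and whose marginal is at most $\lambda_{l\Delta}$ on $\R\setminus\{0\}$. These sets increase with $l$. Pairing with $0$ the values supplied by \eqref{levy} and \eqref{pigeon} shows that $p_1+1\in\Sigma_2$. We claim that
\begin{equation}\label{grow}
j\in\Sigma_l\quad\Longrightarrow\quad j+2p_l-3,\ j+2p_l-2\in\Sigma_{l+1}.
\end{equation}

Let $\delta$ be $2^{6-j}$ or $2^{5-j}$, and let $s\in[l\Delta,(l+1)\Delta]$. Realize some of the jumps of $Y_s$ as the first coordinates of a Poisson process with intensity $\Pi$. Condition on the unordered pairs and on the remaining jumps. Then $Y_s$ is a constant plus a sum $\sum_n\pm a_n$ with independent fair signs, where $\delta/128\le a_n\le\delta/2$.

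Stop this walk when its modulus first reaches $\delta/2$, and reverse all the signs up to that time. Do nothing if it never reaches $\delta/2$. This operation is a measure preserving involution, so it produces an exchangeable pair $(Y_s,Y_s')$. A walk with such steps needs boundedly many of them on average to stop. Hence $\delta\le|Y_s-Y'_s|\le2\delta$ with probability at least $1-C/\sqrt t$.

Restrict further to the event that one of $|E+Y_s|$ and $|E+Y_s'|$ lies in $[2^{p_l},2^{p_l+1})$. Their product then lies in $[2^{2p_l-1},2^{2p_l+3}]$, and so
\[
\delta2^{-2p_l-3}\le|\iota(E+Y_s)-\iota(E+Y_s')|\le\delta2^{-2p_l+2}.
\]
Integrating over $s$ gives a symmetric measure of mass at least $2\sqrt t-C\Delta/\sqrt t\ge\sqrt t$. By \eqref{levy} its marginal is at most $\lambda_{(l+1)\Delta}$. This proves \eqref{grow}.

It follows that $\Sigma_l$ contains a block of $l-1$ consecutive integers, whose left end moves to the right by at most $10t^{1/30}$ at each step. Successive blocks overlap once $l\ge10t^{1/30}+2$. So $\Sigma_{\lfloor t^{1/3}\rfloor}$ contains every integer in $[Ct^{1/15},t^{1/3}]$. For $u$ as in (b), it therefore contains a $j$ with $2^{-6}\le|u|2^{-j}\le2^{-5}$. On the support of the corresponding $\Pi$ we have $2-\cos ux-\cos ux'\ge c$. The integral in (b) is thus at least $c\sqrt t$. \qed

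\section{Fourier decay up to doubly exponential frequencies}

\subsection{Extending the band}

Say that a sub-probability measure $\xi$ is \emph{$U$-flat} if
\[
|\hat\xi(u)|\le U^{-1/100}\qquad\text{for }U^{1/10}\le|u|\le U.
\]
In that case $\int_{-U}^U|\hat\xi|^{200}\le4U^{1/10}$, and Esseen's inequality gives
\begin{equation}\label{ess}
Q(\xi^{*200},1/U)\le CU^{-9/10}.
\end{equation}

\begin{Lemma}\label{L:double}
There is an absolute constant $\theta>0$ such that the following holds for all large $U$. Let $\xi$ be $U$-flat, and let $\tau$ be a measure of mass at most $2$ such that $\xi^{*200}*\tau$ has mass at most $1$. Then the image of $\xi^{*200}*\tau$ under $\iota$ dominates a $U^{4/3}$-flat measure that agrees with it on $\{U^{-\theta}\le|x|\le U^\theta\}$.
\end{Lemma}

\begin{proof}
All constants in this proof are absolute. Put $L:=U^\theta$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $\{1/L\le|y|\le L\}$, supported in $\{1/(2L)\le|y|\le2L\}$, and with first two derivatives $O(L^2)$. We show that the image of $\chi\cdot(\xi^{*200}*\tau)$ is flat.

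Take $U^{2/15}\le|u|\le U^{4/3}$. By Fourier inversion, the transform of this image at $u$ has modulus at most
\[
\int|\Phi(v)|\,|\hat\xi(v)|^{200}\,dv,\qquad\text{where }\Phi(v):=\int\chi(y)e^{-i(u/y+vy)}\,dy .
\]
The phase has first derivative $v-u/y^2$ and second derivative $2u/y^3$. Van der Corput's lemma and integration by parts give
\[
|\Phi(v)|\le L^C\times\begin{cases}|u|^{-1/2}&\text{for all }v,\\ |u|^{-1}&\text{for }|v|\le|u|/(8L^2),\\ v^{-2}&\text{for }|v|\ge8L^2|u|.\end{cases}
\]
The function $|\hat\xi|^{200}$ is the transform of a positive measure, and the Fej\'er kernel is nonnegative. Hence $\int(1-|v-v'|/U)_+|\hat\xi(v)|^{200}dv$ is largest at $v'=0$. So the integral of $|\hat\xi|^{200}$ over any interval of length $U$ is at most $8U^{1/10}$.

For small $\theta$, the contributions to our integral are now bounded as follows, up to factors $L^C$.
\begin{itemize}
\item The range $|v|\le U^{1/10}$ gives $U^{1/10}/|u|\le U^{-1/30}$.
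\item The range $U^{1/10}\le|v|\le U$ gives $U^{-1}$, by flatness.
\item The range $U\le|v|\le8L^2|u|$ gives $|u|^{-1/2}(|u|/U)U^{1/10}\le U^{-7/30}$.
\item The remaining range gives $U^{-1}$.
\end{itemize}
If $\theta$ is small enough, the total is at most $U^{-1/75}=(U^{4/3})^{-1/100}$.
\end{proof}

We shall apply the lemma through the following observation. Let $\nu$ be a probability measure that dominates a measure $\xi$ of mass at least $1-f$, where $f\le10^{-5}$. Then, for each integer $\kappa\ge1$,
\begin{equation}\label{split}
\nu^{*400\kappa}=\xi^{*200}*\tau+\tau',\qquad\tau(\R)\le2,\quad\tau'(\R)\le f^\kappa .
\end{equation}
Indeed, $\nu^{*200}-\xi^{*200}$ has mass at most $200f\le\sqrt f$, and we take $\tau'$ to be its $2\kappa$-th convolution power.

\subsection{Trees with many branches}

We next condition on an event that supplies enough summands in each generation. It is important that this event does not depend on $E$.

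Fix a large integer $n$. Let $p>0$ be the probability that a weight is at least $1$, and put $\kappa_j:=\lfloor\sqrt j\rfloor$. We define laws $\sB_j$, $j\ge n$, on finite rooted trees such that
\begin{equation}\label{Bj}
pj\,\sB_j\le\int_{j^2}^{(j+1)^2}\sP_s\,ds .
\end{equation}
Let $\sB_n$ be the law of the family tree at a uniform time in $[n^2,(n+1)^2]$, conditioned on the root having weight at least $1$.

Suppose that $\sB_j$ is given. A Poisson forest whose intensity dominates the right side of \eqref{Bj} is the union of a Poisson forest with intensity $pj\,\sB_j$ and an independent remainder. Call it \emph{$j$-rich} if the first part has at least $400\kappa_j$ trees. This fails with probability at most $e^{-cj}$. Conditioned on being $j$-rich, the forest consists of $400\kappa_j$ independent trees with law $\sB_j$ and an independent remainder.

Let $\sB_{j+1}$ be the law of the family tree at a uniform time in $[(j+1)^2,(j+2)^2]$, conditioned on the root having weight at least $1$ and a $j$-rich forest. The conditioning event has probability at least $p/2$, so \eqref{Bj} persists.

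By \eqref{dom}, for large $k$ we may split $\FF_k$ in this way simultaneously for all $j\in[k^{1/9},k^{1/4}]$. The probability that it fails to be $j$-rich for one of these $j$ is summable in $k$. Let $\prob^{n,k_0}$ be $\prob$ conditioned on there being no failure with $k\ge k_0$. The forests remain independent under $\prob^{n,k_0}$, and $\prob^{n,k_0}\to\prob$ in total variation as $k_0\to\infty$. We only consider $k_0\ge1$ so large that $\prob^{n,k_0}\le2\prob$. Set
\[
B_k:=\exp\exp(k^{1/8}),\qquad Z_k:=\exp\exp(k^{1/5}).
\]

\begin{Proposition}\label{P:smooth}
For typical $E$ there are $n$ and $k_0$ such that, for all $k\ge k_0$, $0\le\eta\le1/k_0$ and $B_k\le u\le Z_k$,
\begin{equation}\label{smooth}
M_k(E)\le B_k\qquad\text{and}\qquad\big|\E^{n,k_0}\,e^{iuS_k(E+i\eta)}\big|\le u^{-3}.
\end{equation}
\end{Proposition}

\begin{proof}
We may assume that $E$ is tame, and then the first inequality holds for large $k$. For each $n$, the measures $\E^{n,k_0}[\mu_0(\cdot\cap\NN_{k_0})]$ tend to $F^*$ in total variation. So, by \eqref{diff}, we may also assume that for each $n$ there is a $k_0$ with
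\begin{equation}\label{compare}
h_E(\eta)\le\eta+\E^{n,k_0}[\mu_0(I(E,\eta)\cap\NN_{k_0})]\qquad\text{for all small }\eta.
\end{equation}

Put $U_{n-1}:=U(n^2)$ and $U_{j+1}:=U_j^{4/3}$. With $z=E+i\eta$ and $j\ge n$, let
\[
\nu_j^\eta:=\int\sC_{g_\bt(z)}\,\sB_j(d\bt),\qquad r_j:=\sup_{0\le\eta\le\eta_0}\nu_j^\eta\big\{|x|\notin[U_{j-1}^{-\theta},U_{j-1}^\theta]\big\}.
\]

\smallskip\noindent\emph{Step 1: $r_j\le10^{-6}$ for all $j\ge n$, if $n$ is large and then $\eta_0\le1$ is small.}
Suppose first that $j<3n$, so that only times up to $9n^2$ are involved. Use \eqref{Bj}, Proposition~\ref{P:start}(a), and the fact that $\lambda_{9n^2}$ has mass $U_{n-1}^{o(1)}$. With $\sB_j$-probability tending to $1$, uniformly in these $j$, the number of children of the root, $|g_\bt(E)|$ and all the $|g_{\bt_i}(E)|$ are at most $U_{n-1}^{\theta/3}$. In that case $|1/g_\bt(E)|\le|E|+U_{n-1}^{2\theta/3}$. This gives the claim at $\eta=0$ with room to spare. It extends to small $\eta$ by weak continuity, as there are finitely many such $j$.

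Suppose now that $j\ge3n$, and put $\delta_j:=U_{j-1}^{-\theta/2}$. If neither $\bt$ nor any $\bt_i$ has an eigenvalue in $I(E,\delta_j)$, then $|g_\bt(z)|$ and all the $|g_{\bt_i}(z)|$ are at most $1/\delta_j$. So \eqref{count}, \eqref{Bj} and the Cauchy tail bound give $r_j\le e^{Cj^2}(h_E(\delta_j)+\delta_j)$, with $C$ independent of $n$. Since $\log(1/\delta_j)\ge(4/3)^{2j/3}$, tameness gives $h_E(\delta_j)+\delta_j\le\exp(-e^{c\sqrt j})$. Thus, for large $n$,
\begin{equation}\label{rj}
r_j\le\big(h_E(\delta_j)+\delta_j\big)^{1/2}\le10^{-6},\qquad j\ge3n.
\end{equation}

\smallskip\noindent\emph{Step 2: flatness up to an exceptional mass.}
Define $f_n:=r_n$ and $f_{j+1}:=f_j^{\kappa_j}+r_{j+1}$, so that $f_j\le10^{-5}$. We claim that, for $\eta\le\eta_0$, the measure $\nu_j^\eta$ dominates a $U_j$-flat measure of mass at least $1-f_j$.

Under $\sB_n$, the forest at the root has an independent Poisson part with intensity $\sI_{n^2}$. Hence $\nu_n^\eta$ is the image under $\iota$ of $\xi^{*200}*\tau$, where $\tau$ is a probability measure and $\xi$ is compound Poisson with L\'evy measure $\frac1{200}\int\sC_{g_\bt(z)}\,\sI_{n^2}(d\bt)$. By Proposition~\ref{P:start}(b) and continuity in $\eta$, this $\xi$ is $U_{n-1}$-flat when $n$ is large and $\eta_0$ is small. We now fix $n$ and $\eta_0$. Lemma~\ref{L:double} gives the claim for $j=n$.

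Similarly, $\nu_{j+1}^\eta$ is the image under $\iota$ of the convolution of $(\nu_j^\eta)^{*400\kappa_j}$ with a probability measure. So \eqref{split} and Lemma~\ref{L:double} give the inductive step.

\smallskip\noindent\emph{Step 3: $f_j\le U_j^{-c}$ for some $c>0$.}
Take $k_0$ as in \eqref{compare}, $j$ large, $k:=j^5$ and $\eta:=U_j^{-4}$. Tameness gives $\eta\le M_k(E)^{-10}$. Under $\prob^{n,k_0}$, both $\FF_k$ and $\FF_{k+1}$ are $j$-rich.

Let $l\in\{k,k+1\}$. By \eqref{rec}, the measure $\E^{n,k_0}[\sC_{-1/G_l(z)}]$ has $(\nu_j^\eta)^{*400\kappa_j}$ as a convolution factor. If $|G_l(z)|\ge\frac14\eta^{-3/10}=\frac14U_j^{6/5}$, then $\sC_{-1/G_l(z)}$ gives mass at least $1/2$ to $I(0,1/U_j)$. By \eqref{split} and \eqref{ess}, this event has probability at most $CU_j^{-9/10}+2f_j^{\kappa_j}$. Now \eqref{big} and \eqref{compare} yield
\[
h_E(U_j^{-4})\le U_j^{-1/2}+4f_j^{\kappa_j}.
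\]

Choose an integer $D$ with $(4/3)^D\theta\ge8$, so that $\delta_{j+1}\le U_{j-D}^{-4}$. Substituting the last bound into \eqref{rj} gives
\[
f_{j+1}\le f_j^{\kappa_j}+2f_{j-D}^{\kappa_{j-D}/2}+2U_{j-D}^{-1/4}.
\]
Put $\alpha:=(4/3)^{D+1}$. Since $\kappa_j\to\infty$ and $f_j\le10^{-5}$, there is a $j_1$ such that
\[
f_{j+1}\le\max\big(f_j^\alpha,\ f_{j-D}^\alpha,\ U_{j+1}^{-1/(5\alpha)}\big),\qquad j\ge j_1.
\]
Choose $c\le1/(5\alpha)$ so small that $U_{j_1}^{-c}\ge10^{-5}$. Then $f_j\le U_j^{-c}$ for all $j$, by induction.

\smallskip\noindent\emph{Step 4: conclusion.}
For large $k$, $j\in[k^{1/9},k^{1/4}]$ and $U_j^{1/10}\le u\le U_j$,
\[
\big|\E^{n,k_0}e^{iuS_k(z)}\big|\le|\hat\nu_j^\eta(u)|^{400\kappa_j}\le\big(U_j^{-1/100}+U_j^{-c}\big)^{400\kappa_j}\le u^{-3}.
\]
Since $\log\log U_j=j\log(4/3)+O(1)$, these bands cover $[B_k,Z_k]$ for large $k$. It remains to increase $k_0$, which does not change the law of $\FF_k$ for $k$ beyond the new value.
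\end{proof}

\section{The Lebesgue decomposition: Proof of Theorem~\ref{T:main}}

Let $\EE_{n,k_0}$ be the Borel set of those $E$ that satisfy the conclusion of Proposition~\ref{P:smooth} with the given $n$ and $k_0$. These sets increase with $k_0$, their union contains every typical $E$, and $\prob^{n,k_0}\to\prob$. So it suffices to fix $n$ and $k_0$, and to work on $\EE:=\EE_{n,k_0}$ under $\prob':=\prob^{n,k_0}$. Put
\[
L_k:=B_k^5,\qquad\eta_k:=Z_k^{-1/2},\qquad\GG_k:=\sigma(\FF_0,\dots,\FF_{k-1}).
\]
We shall use that $B_{k+1}=B_k^{1+o(1)}$ and $B_{5k}^{\,k}=Z_k^{o(1)}$. Below, $m$ is a sufficiently large integer and $k\ge m$ unless stated otherwise.

\subsection{Averaging over one forest}

For a function $q$, let $\|q\|$ be the sum of its supremum norm and its Lipschitz constant. For real $y$,
\begin{equation}\label{holder}
\Big|\int q\,d\sC_\zeta-q(y)\Big|\le C\|q\|\,|\zeta-y|^{1/2}.
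\end{equation}
Let $\QQ_k$ be the set of sub-probability densities with $\|q\|\le B_k^3$. For $E\in\EE$ and $z=E+i\eta$ with $0\le\eta\le1/k_0$, put $\sigma_k^\eta:=\E'[\sC_{z+S_k(z)}]$.

\begin{Lemma}\label{L:Q}
For any sub-probability measure $\tau$, the measure $\tau*\sigma_k^\eta*\sC_{i\eta_k}$ has a density in $\QQ_k$. If $\eta\ge\eta_k$, then so does $\tau*\sigma_k^\eta$.
\end{Lemma}

\begin{proof}
In both cases the Fourier transform has modulus at most $e^{-\eta_k|u|}$ everywhere, and at most $|u|^{-3}$ for $B_k\le|u|\le Z_k$. The integral of this modulus against $1+|u|$ is therefore $O(B_k^2)$.
\end{proof}

Let $\HH_m$ be the random set of $x$ such that $\dist(x,\Spec\DD_{k-1})\ge2/L_k$ for all $k\ge m$.

\begin{Lemma}\label{L:H}
Almost surely under $\prob'$, $\mu_0$-almost every $x\in\EE$ belongs to some $\HH_m$.
\end{Lemma}

\begin{proof}
Let $E\in\EE$, $\eta:=4/L_k$ and $l\in\{k,k+1\}$. Condition on all the forests except $\FF_l$, and evaluate at $0$ the density given by Lemma~\ref{L:Q} with $\tau=\sC_{R_{l-1}+V_{l+1}}$. This shows that $\E'[\im G_l(E+i\eta)\mid\GG_k]\le\pi B_{k+1}^3$.

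Given $\GG_k$, the points of $\EE$ at distance less than $2/L_k$ from $\Spec\DD_{k-1}$ are covered by $\#\DD_{k-1}$ intervals $I(E,\eta)$ with $E\in\EE$. By \eqref{RN} and \eqref{countk}, those of these points at which $\min(\Gamma_k^2,\Gamma_{k+1}^2)\le B_k$ have expected $\mu_0$-mass at most $Ce^{bk}B_kB_{k+1}^3/L_k$. This is summable. The result follows from the Borel--Cantelli lemma, Lemma~\ref{L:res}, and the bound $M_k\le B_k$ on $\EE$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}(a)}

Averaging over $\FF_k$ alone gives a bound that grows with $k$. We remove this loss by averaging over the forests one after another. Fix $E\in\EE$.

Let $\chi_k$ be $0$ for $|y|\le1/(2L_{k+1})$, $1$ for $|y|\ge1/L_{k+1}$, and linear in between. For a sub-probability density $q$, define
\[
(\Theta_kq)(y):=\chi_k(y)\,y^{-2}q(-1/y),\qquad\Psi_k^\eta q:=(\Theta_kq)*\sigma_k^\eta*\sC_{i\eta_k}.
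\]
Then $\Theta_kq$ is a sub-probability density with $\|\Theta_kq\|\le CL_{k+1}^4\|q\|$, and $\Psi_k^\eta q\in\QQ_k$. If $\|q\|\le Z_k^{1/50}$, which holds in particular for $q\in\QQ_{k+1}$, then \eqref{holder} gives
\begin{equation}\label{close}
\sup\big|\Psi_k^\eta q-(\Theta_kq)*\sigma_k^\eta\big|\le Z_k^{-1/5}.
\end{equation}

Let $\Xi_k\in\GG_k$ be the event that $\dist(E,\Spec\DD_{j-1})\ge1/L_j$ for $m\le j\le k$. On this event, $|\Gamma_k(E)|$ and $|R_{k-1}(E)|$ are at most $L_k$. Put
\[
X_k(q):=\mathbf 1_{\Xi_k}\,\Gamma_k(E)^2\,q(-R_{k-1}(E)).
\]
From \eqref{rec} and $\Gamma_{k+1}=\Gamma_kR_k$ we obtain
\begin{equation}\label{path}
X_{k+1}(q)\le X_k\big((\Theta_kq)(\,\cdot-E-S_k(E))\big).
\end{equation}
Averaging over $\FF_k$ and using \eqref{close} gives, for $\|q\|\le Z_k^{1/50}$,
\begin{equation}\label{step}
\E'[X_{k+1}(q)\mid\GG_k]\le X_k(\Psi_k^0q)+Z_k^{-1/6}.
\end{equation}
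Because $\Psi_k^0q\in\QQ_k$, this can be iterated down to level $m$. For such $q$ we get
\begin{equation}\label{bounded}
\E'X_{k+1}(q)\le C_m:=L_m^2B_m^3+\sum_{j\ge m}Z_j^{-1/6}.
\end{equation}

Now take $K>m$ and $z:=E+i\eta_K$. Let $q_K$ be the density of $\E'[\sC_{z+S_K(z)+V_{K+1}(z)}]$. It belongs to $\QQ_K$ by Lemma~\ref{L:Q}, and
\[
\E'[\im G_K(z)\mid\GG_K]=\pi\int q_K(-y)\,\sC_{R_{K-1}(z)}(dy).
\]
If $I(E,\eta_K)$ meets $\HH_m$, then $\Xi_K$ occurs. On $\Xi_K$, the resolvent identity shows that $\Gamma_K$ and $R_{K-1}$ differ from their values at $E$ by at most $2L_K^2\eta_K$ on the closed disc of radius $\eta_K$ about $E$. Hence \eqref{RN} and \eqref{holder} give
\begin{equation}\label{top}
\E'[\mu_0(I(E,\eta_K)\cap\HH_m)\mid\GG_K]\le2\pi\eta_K\big(X_K(q_K)+Z_K^{-1/6}\big).
\end{equation}

By \eqref{bounded} and \eqref{top}, the measure $\E'[\mu_0(\cdot\cap\HH_m)]$ has a finite lower symmetric derivative at \emph{every} point of $\EE$. The singular part of a finite measure is carried by the points where its symmetric derivative is $+\infty$. So this measure is absolutely continuous on $\EE$. Letting $m\to\infty$ and using Lemma~\ref{L:H}, we see that $\E'[\mu_0]$ is absolutely continuous on $\EE$. It follows that $F^*$ is absolutely continuous. \qed

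\subsection{Proof of Theorem~\ref{T:main}(b)}

The density of $\E[\mu_0]$ equals $\lim_{\eta\downarrow0}\pi^{-1}\E\im G_0(E+i\eta)$ Lebesgue almost everywhere, and $\prob'\le2\prob$. So it suffices to show, for $E\in\EE$, that $\E'\im G_0(E+i\eta_K)$ stays bounded away from $0$ as $K\to\infty$.

Put $\eta:=\eta_K$ and $z:=E+i\eta$. For $k\ge0$, let $w_k$ be the density of $\E'[\sC_{z+S_k(z)+V_{k+1}(z)}]$. Then $\pi w_0(0)=\E'\im G_0(z)$ and $w_K=q_K$. Moreover, $w_k$ is the convolution of $y^{-2}w_{k+1}(-1/y)$ with $\sigma_k^\eta$. Define $\tilde w_K:=w_K$ and $\tilde w_k:=\Psi_k^\eta\tilde w_{k+1}$ for $m\le k<K$. By \eqref{close},
\[
w_m\ \ge\ \tilde w_m-\sum_{k\ge m}Z_k^{-1/5}\prod_{j=m}^{k-1}4L_{j+1}^2\ \ge\ \tilde w_m-Z_m^{-1/6}.
\]

The mass lost in passing from $\tilde w_k$ to $\tilde w_{k-1}$ is at most the mass of $\tilde w_k$ outside $[-L_k,L_k]$. We bound this by the tails of the convolution factors beyond $L_k/3$. One factor has density at most $B_{k+1}^3y^{-2}$; this is also true for $k=K$, since $w_{K+1}\in\QQ_{K+1}$. The factor $\sC_{i\eta_k}$ has a negligible tail. By \eqref{countk}, the tail of $\sigma_k^\eta$ is at most $Ce^{bk}(h_E(\delta)+\delta)$ with $\delta=L_k^{-1/2}$, and $\delta\le M_k(E)^{-1}\le d_E(2bk)$. So the mass of $\tilde w_k$ outside $[-L_k,L_k]$ is $O(e^{-bk})$.

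Fix $m$ so large that $\tilde w_m\in\QQ_m$ has mass at least $1/2$ in $[-L_m,L_m]$ for all $K$. Since $Z_m^{-1/6}$ is much smaller than $1/L_m$, the function $w_m$ has the following property: for some $c>0$ and all large $K$, it is at least $c$ on an interval of length $c$ inside $[-1/c,1/c]$. This property is preserved by $w\mapsto y^{-2}w(-1/y)$. It is also preserved by convolution with $\sigma_k^\eta$ for fixed $k$, since $\sigma_k^\eta\to\sigma_k^0$ weakly. Hence $y^{-2}w_1(-1/y)$ has the property.

It follows that $w_0(0)$ is bounded below, provided that $\sigma_0^0$ has full support. The one-vertex tree has $g_\bt(E)=-1/E$, and a star with $j>E^2$ leaves has $g_\bt(E)=E/(j-E^2)$. These two numbers have opposite signs and an irrational ratio, so their nonnegative integer combinations are dense in $\R$. Each combination is a value of $S_0(E)$ with positive probability. \qed

\section{Localization: Proof of Theorem~\ref{T:loc}}

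Fix $H>2b$. Given $k$, put $l:=\lceil k/2\rceil$. Consider the finite tree formed by $v_l,\dots,v_{2k}$ and their forests, and let $G^{(k)}(j,j')$ be the $(v_j,v_{j'})$ entry of its resolvent at $E$. Let $\mathcal A_k(E)$ be the event that
\[
\dist(E,\Spec\FF_k)<e^{-bk}\qquad\text{or}\qquad|G^{(k)}(k,l)|+|G^{(k)}(k,2k)|>e^{-Hk}.
\]

\begin{Lemma}\label{L:A}
For Lebesgue almost every $E$, $\sum_k\prob(\mathcal A_k(E))<\infty$.
\end{Lemma}

\begin{proof}
We may assume that $h_E(\delta)=o(\delta)$, so that $E$ is tame. By \eqref{countk}, the first alternative has probability $O(e^{-k})$.

For the second, write $|G^{(k)}(k,l)|=|G^{(k)}(k,k)|\prod_{j=l}^{k-1}|R_j'|$, where $R'_j$ solves the first recursion in \eqref{rec} with $R'_{l-1}=0$. Each factor has the form $|S_j(E)+y|^{-1}$, with $y$ independent of $\FF_j$. By Proposition~\ref{P:start}(b) and Esseen's inequality, $Q(Y_t,1/U(t))\le CU(t)^{-9/10}$ for all large $t$. In view of \eqref{dom},
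\[
Q(S_j(E),\delta)\le C\delta^{9/10}\qquad\text{for }l\le j\le2k,\ \delta\ge k^{-3}.
\]
So all the factors are at most $k^3$, except with probability $O(k^{-17/10})$. The same bound, Lemma~\ref{L:spread} and dominated convergence give
\[
\max_{l\le j\le2k}\ \sup_{y\in\R}\ \E\big[\min(|S_j(E)+y|^{-1},k^3)^{1/2}\big]\to0 .
\]
By successive conditioning and Markov's inequality, $\prod_j\min(|R'_j|,k^3)\le e^{-(H+1)k}$ except with probability $e^{-k}$, for large $k$. The entry $G^{(k)}(k,2k)$ is treated in the same way, starting from the other end.
\end{proof}

\begin{Lemma}\label{L:transfer}
Almost surely, for $\mu_0$-almost every transcendental $x$, only finitely many of the events $\mathcal A_k(x)$ occur.
\end{Lemma}

\begin{proof}
As before, it suffices to work under $\prob'$ and on $\EE\cap\HH_m$. Take $k$ with $l>m$, and consider the absolutely continuous measure
\[
J\mapsto\E'\big[\mu_0\{x\in J\cap\EE\cap\HH_m:\mathcal A_k(x)\text{ occurs}\}\big].
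\]
The events $\mathcal A_k(x)$ belong to $\GG_{2k+1}$, which is generated by a countable partition. On each cell of the partition, differentiate the conditional expectation of $\mu_0(\cdot\cap\EE\cap\HH_m)$ along the radii $\eta_K$. By \eqref{top}, \eqref{step} and Fatou's lemma, the density of our measure at almost every $E\in\EE$ is at most
\[
\pi\sup_{q\in\QQ_{2k+1}}\E'\big[\mathbf 1_{\mathcal A_k(E)}X_{2k+1}(q)\big]+\pi\sum_{j>2k}Z_j^{-1/6}.
\]

Now condition on $\FF_l,\dots,\FF_{2k}$, which determine $\mathcal A_k(E)$. Repeated use of \eqref{path} gives $X_{2k+1}(q)\le X_l(\tilde q)$. Here $\tilde q$ is a sub-probability density determined by these forests, and $\|\tilde q\|\le B_{2k+1}^{Ck}\le Z_{l-1}^{1/50}$. By \eqref{bounded}, the expectation above is at most $C_m\prob'(\mathcal A_k(E))$.

By Lemma~\ref{L:A}, the sum over $k$ of the densities is thus finite almost everywhere. Apply the Borel--Cantelli lemma on each bounded set of energies on which this sum is bounded.
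\end{proof}

\noindent{\bf Completion of the proof of Theorem~\ref{T:loc}.}
For transcendental $x$, the solutions of the equations $\sum_{w\sim v}\psi(w)=x\psi(v)$ on $\TT$ form a one-dimensional space. The solution with $\psi(v_0)=1$ has $\psi(v_k)=\psi_k=(-1)^k/\Gamma_k(x)$. On a tree $\bt$ of $\FF_k$ with root $o$, it equals $-\psi_k(A_\bt-x)^{-1}e_o$.

By \eqref{RN}, the integral of $\psi_k^2$ against $\mu_0$ over the transcendental numbers is at most $1$. So, for $\mu_0$-almost every such $x$, we have $|\psi_k|\le k$ for large $k$. Restricting the eigenvalue equation to the finite tree above gives
\[
\psi_k=-G^{(k)}(k,l)\,\psi_{l-1}-G^{(k)}(k,2k)\,\psi_{2k+1}.
\]
By Lemma~\ref{L:transfer}, for large $k$ we have $|\psi_k|\le(2k+1)e^{-Hk}$ and $\sum_{v\in\FF_k}\psi(v)^2\le e^{3bk}\psi_k^2$. Since $H$ may be any large integer, $\psi$ is square summable and has the stated decay. By essential self-adjointness, it is an eigenvector of $A$.

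Thus $\mu_0$ is carried by the algebraic numbers and the eigenvalues of $A$, which form a countable set. By the observation following \eqref{RN}, so is the spectral measure at every other vertex. Finally, each transcendental eigenvalue is simple, and it is an atom of $\mu_0$ because its eigenvector does not vanish at $v_0$. The decay estimate therefore applies to it. \qed

\end{document}
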